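\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb E}\nolimits}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Permutation Groups: Short Straight-Line Programs\\
and Nearly Linear Orbit Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in a group generated by $k$ permutations of $n$ points, any
point can be sent to any other point of its orbit by an element computable
from the generators with $O(k\log n+\log^4 n)$ group operations. Thus the
order of the group, which governs the Babai--Szemer\'edi bound, can be
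replaced with its degree. The construction is randomized and never looks at
the permutations. As a consequence, Schreier trees of logarithmic depth can be
built in nearly linear time for all permutation groups, and every reversible
system given by Boolean circuits is traversed by a word with a grammar of
polynomial size.
\end{abstract}

\section{Introduction}

Let $a_1,\ldots,a_k$ be permutations of an $n$-element set and let $G$ be the
group they generate. A \emph{straight-line program} starts with the identity
and $a_1,\ldots,a_k$, and at each step either multiplies two available
elements or inverts one. Its \emph{length} is the number of steps. For points
$x$ and $y$ in the same orbit, let $\ell(x,y)$ denote the minimum length of a
program that computes a permutation taking $x$ to $y$. In other words, we ask
how succinctly a path from $x$ to $y$ in the Schreier graph can be described.

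Following a shortest path gives $\ell(x,y)<n$. The Reachability Lemma of Babai
and Szemer\'edi \cite{BSz} gives $\ell(x,y)=O(\log^2|G|)$, and in fact bounds
the cost of every element of $G$. Its algorithmic versions, due to Babai
\cite{Bab}, Cooperman \cite{Coo}, and Dixon \cite{Dix}, produce nearly uniform
elements of $G$ with a number of operations polynomial in $k$ and $\log|G|$.
However, $\log|G|$ can be of order $n\log n$, and then these bounds are no
better than the trivial one.

The same parameter appears in algorithms for permutation groups. Babai,
Cooperman, Finkelstein, and Seress \cite{BCFS} construct Schreier trees of
depth $O(\log|G|)$. Cooperman and Finkelstein \cite{CFi} achieve depth
$O(\log n)$, provided that random elements of $G$ are supplied. This dependence
on $|G|$ is one reason why the classical nearly linear time methods are
confined to groups with a small base; see \cite{Ser}. Derandomized squaring
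\cite{RVa} does not depend on $|G|$, but it multiplies the number of
generators at every step and ends with a number polynomial in~$n$.

We address the question whether $\log|G|$ can be replaced with $\log n$ when
the task is to move points. It underlies the work just cited, though we do not
know of a place where it is stated as a formal conjecture. The answer is
affirmative.

\begin{theorem}\label{thm:reach}
For any $k$ permutations of $n$ points and any $x,y$ in the same orbit, we have
$\ell(x,y)=O(k\log n+\log^4 n)$.
\end{theorem}

Both parameters are needed. An $n$-cycle requires $\log\lfloor n/2\rfloor$
steps, because one step at most doubles the length of a word. The
transpositions $a_i=(i,i+1)$ require $k-1$ steps to take $1$ to $k+1$.
Invertibility is needed too. Consider an $n$-state automaton over two letters
that reaches its last state only after reading a prescribed string of length
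$n-1$. By counting, for most such strings any word containing the string needs
a program of length $\Omega(n/\log n)$. We do not know the best exponent of
$\log n$ in Theorem~\ref{thm:reach}; it lies between 1 and 4.

We prove a stronger statement, in which the program is chosen with no access
to the permutations and mixes all points at once. A \emph{random subproduct}
of a list $g_1,\ldots,g_m$ is the element $g_1^{e_1}\cdots g_m^{e_m}$, where
the $e_i$ are independent uniform bits.

\begin{theorem}\label{thm:main}
There is a randomized procedure that, given only $k$ and $n\ge2$, writes a
straight-line program of length $O(k\log n+\log^4 n)$ with $m=O(\log n)$
outputs $g_1,\ldots,g_m$ and has the following property. For any permutations
$a_1,\ldots,a_k$ of a set of at most $n$ points, with probability at least
$1-1/n$ over the choice of the program, a random subproduct $r$ of
$g_1,\ldots,g_m$ satisfies
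$$
\left|\Pr[xr=y]-\frac1{|O|}\right|\le\frac1{n|O|}
$$
for every orbit $O$ and all $x,y\in O$.
\end{theorem}

Theorem \ref{thm:reach} follows, since some subproduct then takes $x$ to $y$.
Breadth-first search with the generators $g_1,\ldots,g_m$ gives the next
result. Running times refer to a random access machine, on which a product of
two permutations costs $O(n)$.

\begin{corollary}
Schreier trees of depth $O(\log n)$, with $O(\log n)$ labels, can be
constructed for all orbits of an arbitrary permutation group by a Monte Carlo
algorithm in time $O(kn\log n+n\log^4 n)$.
\end{corollary}

As the program ignores the action, Theorem \ref{thm:main} also applies to
actions that are too large to be written down. Say that a word over
$a_1^{\pm1},\ldots,a_k^{\pm1}$ \emph{traverses} an action if the walk it
prescribes from any point visits the whole orbit of that point.

\begin{theorem}\label{thm:traverse}
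For every $b\ge2$ there is a context-free grammar of size $O(b^4\log^4b)$
generating a single word $w_b$ with the following property. If
$a_1,\ldots,a_k$ are permutations of $\{0,1\}^d$ computed by Boolean circuits
of total size at most $b$, where $k,d\le b$, then $w_b$ traverses their action.
(The letters $a_i$ with $i>k$ act as the identity.)
\end{theorem}

Applying Theorem \ref{thm:main} to the action on tuples, we obtain the first
levels of a stabilizer chain at a cost independent of its full length.

\begin{theorem}\label{thm:tuples}
Given $k$ generators of a group $G$ of degree $n$ and two $t$-tuples
$\bar x,\bar y$ of points, $t\le n$, one can compute the size of the orbit
$\bar xG$ and find an element taking $\bar x$ to $\bar y$, if there is one, in
time $O(ktn\log n+t^4n\log^4n)$ and with error probability at most $1/n$.
\end{theorem}

In particular, $t$-transitivity can be tested in nearly linear time for each
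fixed $t$. By the classification of finite simple groups, a group of degree
$n\ge8$ contains the alternating group if and only if it is 6-transitive
\cite{Cam}.

\begin{corollary}
Whether $k$ given permutations generate a group containing the alternating
group can be decided by a Monte Carlo algorithm in time
$O(kn\log n+n\log^4n)$.
\end{corollary}

\section{Basic definitions and notation}

Logarithms are to the base 2. In Sections \ref{s:basic-sets}--\ref{ss:proof},
$\Omega$ is a set of size $N$, where $2\le N\le n$. We make no attempt to
optimize absolute constants.

\subsection{Permutations and sets}\label{s:basic-sets}

Permutations act on the right. A real function $f$ on $\Omega$ is regarded as
a row vector, and $fg$ is defined by $(fg)(xg)=f(x)$. Thus
$\ind_Sg=\ind_{Sg}$ for the indicator of a set $S$. We write
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the standard inner product and
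Euclidean norm, and $\|\cdot\|_1$ for the sum of absolute values.

The \emph{displacement} of $S\subseteq\Omega$ under $g$ is
$$
\delta_S(g)=|S\sd Sg|=\|\ind_S-\ind_Sg\|^2=\|\ind_S-\ind_Sg\|_1 .
$$
The triangle inequality gives
\begin{equation}\label{eq:delta}
\delta_S(gg')\le\delta_S(g)+\delta_S(g'),\qquad
|\delta_S(g)-\delta_T(g)|\le2\,|S\sd T|.
\end{equation}

\subsection{Random permutations}

A \emph{random permutation} $h$ of $\Omega$ may have any distribution. Its
\emph{transition matrix} $A(x,y)=\Pr[xh=y]$ is doubly stochastic, and
$\E[fh]=fA$. Consequently,
\begin{equation}\label{eq:energy}
\E\|f-fh\|^2=2\,\langle f,f-fA\rangle .
\end{equation}
We call $h$ \emph{symmetric} if $h^{-1}$ has the same distribution as $h$; then
$A$ is symmetric. The product of $j$ independent copies of $h$ is denoted by
$h^{(j)}$. We measure progress by the parameter
$$
\mu(h)=\max_{x,y}\Pr[xh=y],
$$
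which lies between $1/N$ and 1.

\subsection{Subproducts}

The next lemma is due to Babai, Cooperman, Finkelstein, Luks, and Seress
\cite{BCFLS}. We include its short proof.

\begin{lemma}\label{lem:sub}
Let $a_1,\ldots,a_k$ generate a transitive group on $\Omega$.
\begin{enumerate}
\item
If $\emptyset\ne S\ne\Omega$, then a random subproduct $r$ of
$a_1,\ldots,a_k$ satisfies $\Pr[Sr\ne S]\ge1/2$.
\item
With probability at least $1-N(3/4)^l$, a list of $l$ independent random
subproducts generates a transitive group.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $i$ be the last index with $Sa_i\ne S$, and write
$r=r_1a_i^{e_i}r_2$. Since $Sr_2=S$, we have $Sr=S$ exactly when
$Sr_1a_i^{e_i}=S$. For fixed $r_1$ this cannot hold for both values of $e_i$.

2. Suppose that the subproducts chosen so far have $\nu\ge2$ orbits. The next
one moves each orbit with probability at least $1/2$, and an orbit that is
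moved merges with another. Hence the new number $\nu'$ satisfies
$\E[\nu'-1]\le\frac34\nu-1\le\frac34(\nu-1)$. Now use Markov's inequality.
\end{proof}

The \emph{mixer} of a list $g_1,\ldots,g_m$ is the random permutation
$r(r')^{-1}$, where $r$ and $r'$ are independent random subproducts of the
list. It is symmetric, and one copy of it costs $O(m)$ operations. If $p_x$
denotes the distribution of $xr$, the transition matrix of the mixer is
\begin{equation}\label{eq:gram}
A(x,y)=\Pr[xr=yr']=\langle p_x,p_y\rangle .
\end{equation}
In particular, $A$ is positive semidefinite.

Any random permutation can be replaced by the mixer of a short list with
little increase in $\mu$. This is a variant of the second moment argument of
Erd\H os and R\'enyi \cite{ERe}, in the form used in \cite{Coo,Dix}.

\begin{lemma}[Shortening]\label{lem:short}
For all $\eta,c>0$ there is $C$ with the following property. Let
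$g_1,\ldots,g_m$ be independent copies of a random permutation $g$ of
$\Omega$, where $m\ge C\log n$. With probability at least $1-n^{-c}$ over this
list, its mixer $h$ satisfies $\mu(h)\le(1+\eta)\mu(g)$.
\end{lemma}

\begin{proof}
Put $\sigma=\mu(g)$ and fix $x$. Let $p_i$ be the distribution of
$xg_1^{e_1}\cdots g_i^{e_i}$ over the exponents. Then
$p_{i+1}=(p_i+p_ig_{i+1})/2$, so
$$
\|p_{i+1}\|^2=\tfrac12\bigl(\|p_i\|^2+\langle p_i,p_ig_{i+1}\rangle\bigr)
\le\|p_i\|^2 .
$$
Since $p_i$ is a probability vector, the expectation of
$\langle p_i,p_ig_{i+1}\rangle$ over $g_{i+1}$ is at most $\sigma$. Let
$Y_i=\|p_i\|^2$ if this number exceeds $(1+\eta)\sigma$, and $Y_i=0$ otherwise.
We obtain $\E Y_{i+1}\le\rho\E Y_i$, where
$\rho=\frac12\bigl(1+\frac1{1+\eta}\bigr)<1$. A nonzero $Y_m$ is at least
$1/N$, so $\Pr[Y_m\ne0]\le N\rho^m$. Thus, with probability at least
$1-N^2\rho^m$, we have $\|p_x\|^2\le(1+\eta)\sigma$ for all $x$. The lemma
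follows from \eqref{eq:gram} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Moving one set}\label{s:local}

Suppose that we can already sample a permutation $h$ with $\mu(h)=1/s$. Taking
products of copies of $h$ need not help further, since $h$ may preserve, or
almost preserve, a set $B$ of size about $s$. The generators do move $B$, but
possibly by one point only. In this section we turn such a small displacement
into one of order $s$.

Fix the constants
$$
L=2\cdot10^8,\qquad \beta=\frac1{2L},\qquad c_0=\frac{\beta}{2(L+1)},
$$
and put $J=\lceil2\log n\rceil$.

\begin{definition}
Let $a$ and $h$ be random permutations. An \emph{$(a,h)$-chain} is a random
sequence $u_0,\ldots,u_J$ obtained as follows. Choose $j\in\{0,\ldots,L\}$
uniformly. Let $u_0$ be a copy of $a$ if $j=0$, and a copy of $h^{(j)}$
otherwise. Then set
$$
u_{i+1}=u_i\,h_i\,u_i\qquad(0\le i<J),
$$
where the $h_i$ are fresh independent copies of $h$.
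\end{definition}

The two occurrences of $u_i$ stand for the same element. The words therefore
grow exponentially, while each step costs only one copy of $h$ and two
multiplications.

\begin{lemma}\label{lem:escape}
Assume that $\mu(h)\le1/s$ and that $\Pr[Sa\ne S]\ge1/2$ whenever
$\emptyset\ne S\ne\Omega$. Let $B\subseteq\Omega$ be such that both $B$ and its
complement have at least $s/4$ points. Then, with probability at least $c_0$,
an $(a,h)$-chain contains an element $u$ with $\delta_B(u)>10^{-4}s$.
\end{lemma}

The proof has two ingredients. First, displacement grows geometrically along a
chain once it dominates the typical displacement under $h$. Second, this
starting condition can be met by changing $B$ slightly. The change occurs only
in the analysis.

\subsection{Increasing the displacement}

We estimate the overlap of a set with a random translate by its expectation.
Babai, Beals, and Seress \cite{BBS} use an estimate of this kind to shrink the
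support of a permutation.

\begin{lemma}\label{lem:double}
Let $\mu(h)\le1/s$. Let $S$ be a set and $u_0$ a fixed permutation such that
$d_0=\delta_S(u_0)>0$ and
$$
\Pr[\delta_S(h)>d_0/4]\le1/50 .
$$
Put $u_{i+1}=u_ih_iu_i$ as above. With probability at least $1/2$, we have
$\delta_S(u_i)\ge s/100$ for some $i\le J$.
\end{lemma}

\begin{proof}
Consider one step from a fixed permutation $u$. Let $D=S\sd Su$ and $d=|D|>0$.
Comparing the successive sets $S$, $Su$, $Shu$, $Suhu$, we find that
$$
S\sd Suhu=D\sd(S\sd Sh)u\sd Dhu .
$$
This gives two lower bounds:
$$
\delta_S(uhu)\ge2d-2\,|D\cap Dhu|-\delta_S(h),\qquad
\delta_S(uhu)\ge\delta_S(h)-2d .
$$
Call the step \emph{good} if $\delta_S(uhu)\ge3d/2$, and \emph{bad} otherwise.
By the first bound, it is good if $\delta_S(h)\le d/4$ and
$|D\cap Dhu|\le d/8$. By the second, it is good if $\delta_S(h)\ge4d$. Since
$$
\E|D\cap Dhu|=\E|Du^{-1}\cap Dh|\le d^2/s,
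$$
the probability of a bad step is at most
$$
\varphi(d)=\Pr[\,d/4<\delta_S(h)<4d\,]+8d/s .
$$

Write $d_i=\delta_S(u_i)$. Run the process until a bad step occurs or
$d_i\ge s/100$. As $d_0\ge1$ and $(3/2)^J\ge n\ge s$, this takes at most $J$
steps. The probability of ending with a bad step is at most the expectation of
$\sum_i\varphi(d_i)$, where the sum is over those $i$ from which a step is
made.

We bound this sum for every outcome. The numbers $d_i$ in it are below $s/100$
and increase by factors of at least $3/2$. Hence $\sum_i8d_i/s\le24/100$.
Because $(3/2)^7>16$, each real number lies in at most seven of the intervals
$(d_i/4,4d_i)$, and all these intervals lie above $d_0/4$. The remaining terms
therefore add up to at most $7/50$. The total is less than $1/2$.
\end{proof}

\subsection{Adjusting the set}

The next proof combines averaging along a random walk with the usual threshold
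rounding from the proof of Cheeger's inequality.

\begin{lemma}\label{lem:smooth}
Let $h$ be a random permutation, $S$ a set, and $\tau>0$. Suppose that
$$
\Pr[\delta_S(h^{(j)})>\tau]\le\beta\qquad\text{for all }1\le j\le L .
$$
Then there is a set $T$ such that $|S\sd T|\le8\tau$ and
$\Pr[\delta_T(h)>\tau/8]\le1/50$.
\end{lemma}

\begin{proof}
Let $\hat h$ be $h$ conditioned on $\delta_S(h)\le\tau$, and let $A$ be its
transition matrix. For $j\le L$, the probability that $j$ independent copies
of $h$ all satisfy this condition is at least $1-L\beta=1/2$. Therefore
$$
\Pr[\delta_S(\hat h^{(j)})>\tau]\le2\beta=1/L .
$$
By \eqref{eq:delta}, we always have $\delta_S(\hat h^{(j)})\le L\tau$. It
follows that
$$
\|\ind_S-\ind_SA^j\|_1\le\E\delta_S(\hat h^{(j)})\le2\tau
\qquad(0\le j\le L).
$$
Define $f=\frac1L\sum_{j=0}^{L-1}\ind_SA^j$. This function takes values in
$[0,1]$ and satisfies $\|f-\ind_S\|_1\le2\tau$. Moreover,
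$f-fA=(\ind_S-\ind_SA^L)/L$, so \eqref{eq:energy} yields
\begin{equation}\label{eq:smallenergy}
\E\|f-f\hat h\|^2\le2\,\|f-fA\|_1\le4\tau/L .
\end{equation}

Let $Z$ consist of the points at which $|f-\ind_S|\ge1/4$. Then $|Z|\le8\tau$.
Choose $\theta\in(1/4,3/4)$ uniformly and put $T_\theta=\{z:f(z)>\theta\}$. For
every $\theta$ we have $S\sd T_\theta\subseteq Z$.

Fix a value $g$ of $\hat h$. The set $T_\theta\sd T_\theta g$ is contained in
$(S\sd Sg)\cup Z\cup Zg$, which does not depend on $\theta$ and has at most
$17\tau$ points. A point $z$ belongs to $T_\theta\sd T_\theta g$ with
probability at most $2|f(z)-(fg)(z)|$. By the Cauchy--Schwarz inequality,
$$
\E_\theta\,\delta_{T_\theta}(g)\le2\sqrt{17\tau}\;\|f-fg\| .
$$
Averaging over $g$ and using \eqref{eq:smallenergy}, we find a set
$T=T_\theta$ with
$$
\E\delta_T(\hat h)\le4\sqrt{17}\,\tau/\sqrt L\le17\tau/\sqrt L .
$$
Hence $\Pr[\delta_T(\hat h)>\tau/8]\le136/\sqrt L<1/100$. Removing the
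conditioning adds at most $\beta<1/100$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:escape}}

Put $\tau_i=2^{-i}\,10^{-4}s$. We define sets $S_0=B,S_1,S_2,\ldots$ and stop
at the first index $i$ for which the initial element $u_0$ of the chain
satisfies
\begin{equation}\label{eq:stop}
\Pr[\delta_{S_i}(u_0)>\tau_i]\ge\frac{\beta}{L+1} .
\end{equation}
If \eqref{eq:stop} fails, then
$\Pr[\delta_{S_i}(h^{(j)})>\tau_i]<\beta$ for every $1\le j\le L$, since each
$j$ is chosen with probability $1/(L+1)$. In this case
Lemma~\ref{lem:smooth} provides a set $S_{i+1}$ with
\begin{equation}\label{eq:next}
|S_i\sd S_{i+1}|\le8\tau_i,\qquad
\Pr[\delta_{S_{i+1}}(h)>\tau_{i+1}/4]\le1/50 .
\end{equation}
These sets depend on the distributions of $a$ and $h$, but not on the sampled
chain.

Every $S_i$ satisfies $|B\sd S_i|\le16\tau_0<s/4$ and so is a nonempty proper
subset of $\Omega$. If $\tau_i<1$, the choice $j=0$ alone gives probability at
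least $1/(2(L+1))$ in \eqref{eq:stop}. Thus the construction does stop, say at
$i$.

If $i=0$, then \eqref{eq:stop} proves the lemma. Let $i>0$. By
\eqref{eq:next}, Lemma~\ref{lem:double} applies to $S_i$ and to every value of
$u_0$ with $\delta_{S_i}(u_0)>\tau_i$. So, with probability at least
$\beta/(2(L+1))=c_0$, the chain contains an element $u$ with
$\delta_{S_i}(u)\ge s/100=100\tau_0$. By \eqref{eq:delta},
$$
\delta_B(u)\ge100\tau_0-32\tau_0>\tau_0=10^{-4}s . \qed
$$

\section{Mixing all points}\label{s:global}

We now prove Theorem \ref{thm:main}. In Subsection \ref{ss:improve} we use
chains to reduce $\mu$ by a constant factor. The resulting random permutation
is more expensive to sample, and Lemma \ref{lem:short} restores the original
cost while keeping a part of the gain. The program of Subsection
\ref{ss:program} alternates these two operations. A similar alternation, of
powering and degree reduction, is used by Reingold \cite{Rei}.

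\subsection{Gaining a constant factor}\label{ss:improve}

Put $\eps=10^{-6}$ and $q=\lceil4(J+1)/(c_0\eps)\rceil=O(\log n)$. Given $a$
and $h$, sample $R$ independent $(a,h)$-chains, and let $U$ be the multiset of
their $R(J+1)$ elements. With $U$ fixed, define a random permutation $v$ as
follows: choose $u\in U$ uniformly, and let $v$ be $u$, $u^{-1}$, or the
identity with probabilities $1/4$, $1/4$, and $1/2$. Finally, put
$$
h^+=h'\,v^{(2q)}\,h'',
$$
where $h'$ and $h''$ are copies of $h$ and all factors are independent.

\begin{lemma}\label{lem:improve}
Let $a$ be as in Lemma \ref{lem:escape} and let $h$ be symmetric.
\begin{enumerate}
\item
For every $U$ we have $\mu(h^+)\le\mu(h)$.
\item
If $\mu(h)\ge3/(2N)$, then $\mu(h^+)\le(1-\eps)\mu(h)$ with probability at
least $1-Ne^{-c_0R/8}$ over $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ and $W$ be the transition matrices of $h$ and $v$. Both are symmetric,
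and the eigenvalues of $W$ lie in $[0,1]$. The transition matrix of $h^+$ is
$AW^{2q}A$. Its entries are averages of entries of $A$, which proves Item 1.

For Item 2, write $\mu(h)=1/s$, so that $N\ge3s/2$. Let
$f_x=sA(x,\cdot)$. The $(x,y)$-entry of $AW^{2q}A$ equals
$s^{-2}\langle f_xW^q,f_yW^q\rangle$. It therefore suffices to prove, for each
$x$, that
\begin{equation}\label{eq:goal}
\|f_xW^q\|^2\le(1-\eps)s
\end{equation}
with probability at least $1-e^{-c_0R/8}$.

Fix $x$ and put $f=f_x$ and $f^*=fW^q$. The values of $f$ lie in $[0,1]$ and
sum to $s$, whence $\|f^*\|^2\le\|f\|^2\le s$. We may assume that
$\|f\|^2>(1-\eps)s$, that is, $\sum_zf(z)(1-f(z))<\eps s$. Let
$B=\{z:f(z)\ge1/2\}$. Since $|f-\ind_B|=\min\{f,1-f\}$, we have
\begin{equation}\label{eq:close}
\|f-\ind_B\|^2\le\eps s,\qquad\|f-\ind_B\|_1\le2\eps s .
\end{equation}
Thus $|B|$ differs from $s$ by at most $2\eps s$, and Lemma~\ref{lem:escape}
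applies to $B$. Note that $B$ does not depend on $U$.

Call $u\in U$ \emph{useful} if $\delta_B(u)>10^{-4}s$. By the Chernoff bound,
with probability at least $1-e^{-c_0R/8}$, at least $c_0R/2$ of the chains
contain a useful element. Suppose that this happens. Then the useful elements
form a fraction of at least $c_0/(2(J+1))$ of $U$.

We have $\lambda^{2q}(1-\lambda)\le1/(2q)$ for $\lambda\in[0,1]$. Expanding $f$
in eigenvectors of $W$, we get
$$
\frac1{|U|}\sum_{u\in U}\|f^*-f^*u\|^2
=4\,\langle f^*,f^*-f^*W\rangle\le\frac{2s}q .
$$
By the choice of $q$, some useful $u$ satisfies
\begin{equation}\label{eq:useful}
\|f^*-f^*u\|^2\le\eps s .
\end{equation}
Suppose that \eqref{eq:goal} is false. Since
$(1-\lambda^q)^2\le1-\lambda^{2q}$ on $[0,1]$, we then have
\begin{equation}\label{eq:stays}
\|f-f^*\|^2\le\|f\|^2-\|f^*\|^2<\eps s .
\end{equation}
Together, \eqref{eq:close}, \eqref{eq:useful}, and \eqref{eq:stays} give
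$$
\frac{\sqrt s}{100}<\|\ind_B-\ind_Bu\|
\le2\|\ind_B-f\|+2\|f-f^*\|+\|f^*-f^*u\|
\le5\sqrt{\eps s}=\frac{\sqrt s}{200},
$$
a contradiction.
\end{proof}

\subsection{The program}\label{ss:program}

Let $l=R=m=\lceil C\log n\rceil$, where $C$ is a sufficiently large absolute
constant. To \emph{sample} one of the random permutations below means to make
the random choices in its definition and to append the corresponding
multiplications and inversions to the program.

\begin{enumerate}
\item
Sample $l$ random subproducts $b_1,\ldots,b_l$ of $a_1,\ldots,a_k$. From now
on, $a$ denotes a random subproduct of $b_1,\ldots,b_l$. Let the current list
consist of $m$ copies of the identity.
\item
Repeat the following \emph{phase} $P=\lceil(2/\eps)\ln n\rceil$ times. Let $h$
be the mixer of the current list. Sample $R$ independent $(a,h)$-chains,
thereby fixing $U$. Replace the current list with $m$ independent samples
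of~$h^+$.
\item
Output $m$ independent samples $g_1,\ldots,g_m$ of the mixer of the current
list.
\end{enumerate}

No choice made here depends on the values of $a_1,\ldots,a_k$.

\begin{lemma}\label{lem:length}
The program has length $O(k\log n+\log^4n)$.
\end{lemma}

\begin{proof}
Step 1 costs $O(kl)$ operations. A chain costs $O(l+(L+J)m)=O(\log^2n)$, so $U$
costs $O(\log^3n)$. Once $U$ is available, a sample of $h^+$ costs
$O(m+q)=O(\log n)$. Thus each of the $O(\log n)$ phases costs $O(\log^3n)$.
Step 3 costs $O(m^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

Fix an orbit $\Omega$ of the group generated by $a_1,\ldots,a_k$ and restrict
all permutations to it. We may assume that $N=|\Omega|\ge2$. As there are at
most $n$ orbits, it suffices to bound the probability of failure on $\Omega$
by $n^{-2}$.

By Lemma \ref{lem:sub}, except with probability $n(3/4)^l$, the elements
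$b_1,\ldots,b_l$ generate a transitive group on $\Omega$, and then $a$ satisfies
the hypothesis of Lemma~\ref{lem:escape}. In each phase, conditionally on the
earlier choices, we apply Lemma~\ref{lem:improve} and then
Lemma~\ref{lem:short} with $\eta=\eps/2$. Since $P=O(\log n)$, for large enough
$C$ the probability that any of these applications, or Step 1, fails is at
most $n^{-2}/2$. Assume that none fails.

Let $\mu$ and $\mu'$ be the parameters of the mixer before and after a phase.
If $\mu\ge3/(2N)$, then
$$
\mu'\le(1+\eps/2)(1-\eps)\mu\le(1-\eps/2)\mu .
$$
Otherwise $\mu'\le(1+\eps/2)\mu\le1.6/N$. In both cases,
$$
\mu'\le\max\{(1-\eps/2)\mu,\ 1.6/N\} .
$$
As $(1-\eps/2)^P\le1/n$, the mixer $h$ used in Step 3 has $\mu(h)\le1.6/N$.

The transition matrix $A$ of $h$ is positive semidefinite, has trace at most
$1.6$, and has eigenvalue 1 on the constant functions. Therefore
$\langle f,fA\rangle\le0.6\,\|f\|^2$ for every $f$ with sum zero. Fix $x$, let
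$p_i$ be the distribution of $xg_1^{e_1}\cdots g_i^{e_i}$ over the exponents,
and put $f_i=p_i-\ind_\Omega/N$. Then $f_{i+1}=(f_i+f_ig_{i+1})/2$. Taking the
expectation over $g_{i+1}$, we obtain
$$
\E\|f_{i+1}\|^2=\tfrac12\bigl(\|f_i\|^2+\langle f_i,f_iA\rangle\bigr)
\le0.8\,\|f_i\|^2 .
$$
Since $\|f_0\|\le1$, Markov's inequality shows that $\|f_m\|\le n^{-2}$ for all
starting points $x$, except with probability $n^5\,0.8^m$. This is at most
$n^{-2}/2$ for large enough $C$. Outside the exceptional events we have
$$
|p_m(y)-1/N|\le n^{-2}\le1/(nN)
$$
for all $x,y\in\Omega$. With Lemma \ref{lem:length}, this proves the theorem.
\qed

\section{Applications to larger actions}

\subsection{Proof of Theorem \ref{thm:traverse}}

Up to the choice of circuits, there are $2^{O(b\log b)}$ actions of the kind
described in the theorem. Extend each of them to $b$ generators by adding
identity permutations, and take their disjoint union. This is one action on
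$n=2^{O(b\log b)}$ points. By Theorem \ref{thm:main}, some program of length
$O(b^4\log^4b)$ has outputs $g_1,\ldots,g_m$ whose subproducts take each point
to every point of its orbit.

Read this program as computing words, with no cancellation. Let $z_{m+1}$ be
the empty word, and define
$$
z_i=z_{i+1}\,g_i\,z_{i+1}\,g_i^{-1}\qquad(i=m,\ldots,1).
$$
By downward induction, $z_i$ evaluates to the identity, and every subproduct of
$g_i,\ldots,g_m$ is the value of a prefix of $z_i$. Hence $w_b=z_1$ traverses
the action. To obtain a grammar, introduce one nonterminal for each computed
word and one for its formal inverse. The size of the grammar is linear in the
length of the program plus $b+m$. \qed

\subsection{Proof of Theorem \ref{thm:tuples}}

We use the standard sifting procedure of Sims (see \cite{Ser}) and, as in
\cite{CFi}, build shallow Schreier trees from random elements. The point is
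that these elements need only look random on $t$-tuples.

Let $G$ act on a set $X$ of size $n\ge2$. Apply Theorem \ref{thm:main}, with
$4n^t$ in place of $n$, to the action of $G$ on $X^t$. We evaluate the program
on $X$ itself, which takes time $O(ktn\log n+t^4n\log^4n)$. A random subproduct
$r$ of its outputs can then be computed in time $O(tn\log n)$. Except with
probability $1/(4n)$, it has the following property.
\begin{itemize}
\item[$(*)$]
For each $\bar z\in X^t$, an event determined by $\bar zr$ is at most $5/4$
times as likely as it would be for a uniform element $r$ of $G$.
\end{itemize}

Write $\bar x=(x_1,\ldots,x_t)$. Let $G_i$ be the pointwise stabilizer of
$x_1,\ldots,x_i$, with $G_0=G$, and let $\Omega_i=x_iG_{i-1}$. For
$i=1,\ldots,t$ in turn, we construct a tree of depth $O(\log n)$ on $\Omega_i$
that is rooted at $x_i$ and labeled with elements of $G_{i-1}$. Multiplying the
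labels on a path gives, for any $z\in\Omega_i$, an element
$\pi_i(z)\in G_{i-1}$ with $x_i\pi_i(z)=z$, in time $O(n\log n)$.

Suppose that the first $i-1$ trees are available. Given $r$, put $r_0=r$ and
$$
r_j=r_{j-1}\,\pi_j(x_jr_{j-1})^{-1}\qquad(1\le j<i).
$$
Then $r_{i-1}\in G_{i-1}$. If $r$ were uniform in $G$, then $r_{i-1}$ would be
uniform in $G_{i-1}$. Furthermore, $r^{-1}r_{i-1}$ depends only on
$x_1r,\ldots,x_{i-1}r$. Thus, for $z\in\Omega_i$, the point $zr_{i-1}$ is
determined by the image under $r$ of the $t$-tuple
$(x_1,\ldots,x_{i-1},z,\ldots,z)$. By $(*)$, the restriction of $r_{i-1}$ to
$\Omega_i$ satisfies
$$
\mu(r_{i-1})\le\frac5{4|\Omega_i|} .
$$

Draw $m'=O(\log n)$ independent copies of $r_{i-1}$. If $|\Omega_i|\ge2$, apply
Lemma~\ref{lem:short} with $\eta=1/5$ and $c=3$. Except with probability
$n^{-3}$, the distributions in \eqref{eq:gram} satisfy
$\|p_z\|^2\le3/(2|\Omega_i|)$ for all $z\in\Omega_i$. Each $p_z$ is then
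supported on at least $2|\Omega_i|/3$ points, so any two supports meet. It
follows that the Schreier graph of the sampled elements and their inverses on
$\Omega_i$ is connected and has diameter at most $2m'$. This is trivially true
also if $|\Omega_i|=1$. Breadth-first search from $x_i$ finds $\Omega_i$ and
the required tree.

Building all the trees takes time $O(t^2n\log^2n)$. The total probability of
failure is at most $1/(4n)+tn^{-3}\le1/n$. We now have
$$
|\bar xG|=|G:G_t|=\prod_{i=1}^t|\Omega_i| .
$$
To treat $\bar y$, do the following for $i=1,\ldots,t$. If the current $i$-th
coordinate $y_i$ is not in $\Omega_i$, report that $\bar y\notin\bar xG$.
Otherwise replace $\bar y$ with $\bar y\,\pi_i(y_i)^{-1}$. Before the $i$-th
step, the first $i-1$ coordinates of $\bar y$ are $x_1,\ldots,x_{i-1}$, so a
negative report is correct. If all steps succeed, the inverse of the product
of the applied permutations takes $\bar x$ to the original tuple $\bar y$.
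\qed

\end{document}
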